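\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\frq}{\mathfrak{q}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Fr}{Fr}

\begin{document}

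\title[Picard groups of plane curves]{On the Picard groups of plane curves\\ over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider an analogue, for plane curves over number fields, of Noether's theorem on surfaces in $\PP^3$. We prove that over every number field, and in every degree, there is a smooth plane curve whose Jacobian has no non-zero rational point, so that its Picard group is infinite cyclic. In odd degree the generator can be taken to be the hyperplane class, and the homogeneous coordinate ring of the curve is then factorial. The main step is to construct twists of rank zero for abelian varieties with an action of $\mu_\ell$, over base fields that need not contain the $\ell$-th roots of unity. For this we show that certain higher Bockstein homomorphisms of a Selmer complex can be prescribed arbitrarily, and we then apply Ramsey theory.
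\end{abstract}

\thanks{Mathematics Subject Classification: 11G30 (primary), 11G10, 11R34, 14C22, 14H50 (secondary).}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{The aim of the article}

\subsubsection{}
Let $C$ be a smooth plane curve of degree $d\ge 3$ over a number field $K$, with Jacobian $J_C$.

The line bundles of degree zero on $C$ form a subgroup of finite index in $J_C(K)$. The group $\Pic(C)$ is therefore finitely generated, and its rank exceeds that of $J_C(K)$ by one.

An equation for $C$ defines a hypersurface in the three-dimensional scheme $\PP^2_{\calO_K}$, and so it is natural to compare $C$ with a surface in $\PP^3$. The theorem of Noether and Lefschetz says that a very general complex surface of degree at least four has infinite cyclic Picard group, and Terasoma \cite{terasoma} showed that such surfaces exist over $\QQ$. The corresponding existence problem for curves is the following.
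\medskip

\noindent{\bf Question.} Given $K$ and $d$, is there a smooth plane curve $C$ of degree $d$ over $K$ for which $J_C(K)$ vanishes, and hence for which $\Pic(C)$ is isomorphic to $\ZZ$?
\medskip

One expects such curves to be plentiful. However, Hilbert's Irreducibility Theorem, which is the basis of Terasoma's argument, bounds the rank of a specialised Jacobian only from below. To our knowledge the question has been open for general $d$ even when $K=\QQ$, and even if one asks only that $J_C(K)$ be finite.

\subsubsection{}
For $d=3$ an affirmative answer over every number field was given by Mazur and Rubin \cite[Th. 1.1]{mr10}. Individual curves of small degree can be treated by explicit descent, as in the work of Schaefer \cite{schaefer}.

The closest result that we know of in large degree is due to Yu \cite[Th. 4]{yu}. He assumes that $K$ contains the $\ell$-th roots of unity for an odd prime $\ell$ and that $f$ is a polynomial of degree prime to $\ell$ with full symmetric Galois group. He then shows that infinitely many twists of the curve $y^\ell=f(x)$ have trivial $(1-\zeta_\ell)$-Selmer group. Over such a field this gives smooth plane curves of degrees $\ell$ and $\ell+1$ with finite Mordell-Weil group. Related distribution results are proved by Keliher and Park \cite{kp}.

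Smith \cite{smith1,smith2} has determined the distribution of $\ell^\infty$-Selmer groups in many twist families. His main theorem requires the twisting automorphisms to commute with the Galois action and, for odd $\ell$, it excludes a form of self-duality. Koymans and Smith \cite{ks} treat the $3$-Selmer groups of cubic twists of elliptic curves over $\QQ$, where the first of these conditions fails.

If $K$ and $d$ are arbitrary, then there are three difficulties in using twists. The automorphisms of a plane curve are usually not defined over $K$. Its Jacobian usually has several factors, all of which must be controlled. Finally, each factor is subject to a parity condition.

\subsection{The main results}

\subsubsection{}
We shall answer the above question in all cases.

\begin{theorem}\label{main}
Let $K$ be a number field and $d\ge 3$ an integer. Then there is a smooth plane curve $C$ of degree $d$ over $K$ with $J_C(K)=0$ that has the following further property.
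\begin{itemize}
\item[(i)] If $d$ is odd, then $\Pic(C)$ is generated by $\calO_C(1)$.
\item[(ii)] If $d$ is even, then $\Pic(C)$ is generated by the class of a $K$-rational point.
\end{itemize}
If $d\ge 4$, then there are infinitely many such curves that are pairwise non-isomorphic over $\overline K$.
\end{theorem}

\begin{corollary}\label{cor}
Let $K$ be a number field and $d\ge 3$ an integer.
\begin{itemize}
\item[(i)] If $d$ is odd, then there is a non-singular ternary form $f$ of degree $d$ for which $K[x,y,u]/(f)$ is a unique factorisation domain.
\item[(ii)] If $d$ is even, then there is a non-singular ternary form $f$ of degree $d$ for which $K[y,u]/(f(1,y,u))$ is a principal ideal domain.
\end{itemize}
\end{corollary}

\begin{remark}
Our curves have non-trivial geometric automorphisms. We do not prove that curves with $J_C(K)=0$ are Zariski dense among all plane curves of degree $d$, nor that the generator of $\Pic(C)$ can be taken to be $\calO_C(1)$ when $d$ is even.
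\end{remark}

\subsubsection{}
The curves in Theorem \ref{main} have equations $\Phi(y)=\Psi(u)$, where $\Phi$ has degree $d$ and $\Psi$ is a composite of binomials $c+\alpha u^\ell$ of odd prime degree. They are thus reached from the rational curve $\Phi(y)=u$ by a chain of $\mu_\ell$-covers. In \S\ref{curves section} we construct these covers one at a time. At each step we choose $c$ by Hilbert irreducibility and then choose $\alpha$ so that the Prym variety has rank zero.

The existence of $\alpha$ is a case of Theorem \ref{twist thm}, the proof of which occupies \S\S\ref{twist section}--\ref{parity section} and Appendix \ref{appendix}.

In \S\ref{selmer section} we represent the Selmer complexes of a family of twists by matrices of a fixed size. These matrices have a Taylor expansion in the twisting cocycles, and its coefficients are computed by Bockstein homomorphisms. In \S\ref{descent section} we show that one entry of the coefficients of a suitable high order can be prescribed arbitrarily. The coefficients of lower order are not under our control to the same precision, but the Ramsey theorem of Ne\v set\v ril and R\"odl allows us to make them cancel. The result is a very small perturbation of the matrix that increases its rank. In \S\ref{parity section} we deal with parity by means of the arithmetic local constants of Mazur and Rubin \cite{mr07}.

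Selmer complexes and their Bockstein homomorphisms are due to Nekov\'a\v r \cite{nek}. For the relation between higher Bockstein homomorphisms and Massey products see \cite{llsww}. The principle that higher descents can be controlled by a multilinear invariant of a cube of twists, combined with a Ramsey-type argument, is due to Smith \cite{smith1}. Matrices that are polynomial in twisting variables are used for a different purpose in \cite[\S25]{liu}. The term `silent' is borrowed from Mazur and Rubin \cite{mr18}.

\subsection{General notation}

We write $[n]$ for $\{1,\dots,n\}$ and $[g,h]$ for the commutator $ghg^{-1}h^{-1}$. All cochains are continuous.

The absolute Galois group of a field $L$ is $G_L$. For a set $S$ of places of $K$ we write $G_S$ for the Galois group of the maximal extension of $K$ unramified outside $S$. For a finite place $v$ we write $G_v$ for a decomposition group at $v$ and $\Fr_v$ for an arithmetic Frobenius element in it.

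We write $H^1_f$ for the local and global groups of Bloch and Kato \cite{bk}. If $W$ is a direct summand of the rational $\ell$-adic Tate module of an abelian variety (with coefficients extended), then $H^0(K_v,W)$ vanishes for every finite place $v$ and $H^1(K_v,W)$ vanishes if $v\nmid\ell$. For a lattice $T$ in $W$ the group $H^1_f(K_v,T)$ is the full pre-image of $H^1_f(K_v,W)$.

\section{Twists of abelian varieties}\label{twist section}

In \S\S\ref{twist section}--\ref{parity section} and in Appendix \ref{appendix} we fix an odd prime $\ell$. We write $\mu$ for the group of $\ell$-th roots of unity in $\overline K$, fix a generator $z$ of $\mu$ and set $K':=K(\mu)$.

We also fix a primitive $\ell$-th root of unity $\zeta$ in $\overline\QQ_\ell$ and set
\[ E:=\QQ_\ell(\zeta),\qquad \calO:=\ZZ_\ell[\zeta],\qquad t:=\zeta-1,\qquad \FF:=\calO/t\calO=\FF_\ell .\]

\subsection{Statement of the result}

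\begin{definition}
A `$\mu$-variety' is a non-zero abelian variety $A$ over $K$ with a $G_K$-equivariant homomorphism $\mu\to\Aut(A_{\overline K})$ under which $1+z+\dots+z^{\ell-1}$ acts as zero.

For a cocycle $\xi:G_K\to\mu$, the twist $A_\xi$ is the $\mu$-variety with the same geometric points as $A$ on which each $g$ in $G_K$ acts as $\xi(g)g$.
\end{definition}

For a $\mu$-variety $A$ we set $V:=E\otimes_{\ZZ_\ell}T_\ell(A)$. This is the direct sum of its eigenspaces $V_\chi$ for the non-trivial characters $\chi:\mu\to E^\times$. These spaces are permuted by $G_K$ and preserved by $G_{K'}$. They are conjugate under $\Gal(E/\QQ_\ell)$, and so the integers
\[ n(A):=\dim_E V_\chi\quad\text{and}\quad r(A):=\dim_E H^1_f(K',V_\chi)\]
do not depend on $\chi$. If $r(A)$ vanishes, then $A(K')$ is finite by Kummer theory.

We shall use the following hypotheses.
\begin{itemize}
\item[(H$_1$)] Each $V_\chi$ is an absolutely irreducible representation of $G_{K'}$.
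\item[(H$_2$)] Some element of $G_{K'}$ has no non-zero fixed point in $A[\ell]$.
\item[(H$_3$)] The integer $n(A)$ is odd.
\end{itemize}
Each of them is invariant under twisting. For (H$_2$) this is because the kernels of the powers of $z-1$ filter $A[\ell]$, and twisting does not change the graded pieces.

\begin{theorem}\label{twist thm}
Let $A$ be a $\mu$-variety that satisfies {\rm (H$_1$)--(H$_3$)} and let $\Sigma$ be a finite set of places of $K$. Then there is a cocycle $\xi:G_K\to\mu$ whose class is locally trivial at $\Sigma$ and for which $r(A_\xi)=0$. In particular, $A_\xi(K)$ is finite.
\end{theorem}

\subsection{Silent modules}\label{silent section}

From now until the end of \S\ref{parity section} we assume that $A$ satisfies (H$_2$). We fix a finite set $S$ of places of $K$ that contains the archimedean places, the $\ell$-adic places and the places of bad reduction for $A$.

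\subsubsection{}
We call an element of $G_{K'}$ `silent' if it has no non-zero fixed point in $A[\ell]$. We write $\calP$ for the infinite set of primes $q\notin S$ for which $\Fr_q$ belongs to $G_{K'}$ and is silent, and we set
\[ G:=G_{S\cup\calP}.\]

We call a finite $\FF[G_K]$-module $N$ `silent' if $\sigma-1$ acts bijectively on $N$ for every silent $\sigma$. This property passes to subquotients, to extensions and to the dual $N^*:=\Hom(N,\mu)$. It implies that $H^0(K',N)$ vanishes.

\begin{lemma}\label{silent lemma}
Let $N$ be a silent module.
\begin{itemize}
\item[(i)] One has $H^i(K_q,N)=0$ for all $i$ and all $q$ in $\calP$.
\item[(ii)] If $S\subseteq S'\subseteq S''\subseteq S\cup\calP$ and $N$ is unramified outside $S'$, then the inflation maps $H^i(G_{S'},N)\to H^i(G_{S''},N)$ are bijective.
\end{itemize}
\end{lemma}

\begin{proof}
Neither $N$ nor $N^*$ has a non-zero $G_q$-invariant. Claim (i) therefore follows from local duality and the local Euler characteristic formula.

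If $N$ is unramified at $q$, then $N(-1)$ has no cohomology over the residue field of $q$. For finite sets claim (ii) thus follows from the Gysin sequence in \'etale cohomology, and in general one passes to the direct limit.
\end{proof}

\subsubsection{}\label{pt}
For $S'\supseteq S$ and a finite subset $\Sigma$ of $S'$ we write $H^i(G_{S'},\Sigma;N)$ for the cohomology of the mapping fibre of the restriction map on cochains
\[ C^\bullet(G_{S'},N)\to\bigoplus_{v\in\Sigma,\ v\nmid\infty}C^\bullet(G_v,N).\]

Suppose that $S'$ is finite and is the disjoint union of $\Sigma$ and $\Sigma'$. Since $\ell$ is odd, Poitou-Tate duality says that for every finite $\FF[G_{S'}]$-module $N$ the cup product
\begin{equation}\label{duality}
\langle\,,\rangle: H^i(G_{S'},\Sigma;N)\times H^{3-i}(G_{S'},\Sigma';N^*)\to H^3(G_{S'},S';\mu)=\FF
\end{equation}
is a perfect pairing (see \cite[Th. 6.3.4]{nek}).

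If $N$ is a silent $G$-module, then Lemma \ref{silent lemma} shows that neither these groups nor this pairing change if a prime in $\calP$ is added to $S'$, or moved between $\Sigma$ and $\Sigma'$. In particular, $H^i(G,S;N)$ is then finite and dual to $H^{3-i}(G,N^*)$.

\subsection{The proof of Theorem \ref{twist thm}}

We shall call a cocycle $G_K\to\mu$ `admissible' if it factors through $G$ and its class is locally trivial at $S$. The next two results are proved in \S\ref{descent section} and \S\ref{parity section} respectively.

\begin{proposition}\label{descent prop}
Assume {\rm (H$_1$)} and {\rm (H$_2$)}. Assume also that either $r(A)\ge2$, or that $r(A)=1$ and $[K':K]$ is odd. Then $r(A_\xi)<r(A)$ for some admissible cocycle $\xi$.
\end{proposition}

\begin{proposition}\label{parity prop}
Assume {\rm (H$_2$)} and that $[K':K]$ is even.
\begin{itemize}
\item[(i)] One has $r(A_\xi)\equiv r(A)\pmod 2$ for every admissible cocycle $\xi$.
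\item[(ii)] If {\rm (H$_3$)} holds, then $r(A_\xi)\not\equiv r(A)\pmod 2$ for some cocycle $\xi$ whose class is locally trivial at $S$.
\end{itemize}
\end{proposition}

To deduce Theorem \ref{twist thm} we take $S$ to contain $\Sigma$. If $[K':K]$ is even, then by Proposition \ref{parity prop}(ii) we may assume that $r(A)$ is even. We now apply Proposition \ref{descent prop} repeatedly, enlarging $S$ after each twist. The integer $r(A)$ decreases at each step and, if $[K':K]$ is even, it remains even by Proposition \ref{parity prop}(i). It therefore reaches zero.

\section{Selmer complexes}\label{selmer section}

Let $W$ be a finite direct sum of subspaces of $V$ that are stable under $\mu$ and $G_K$. By a `lattice' in $W$ we shall mean a $G_K$-stable $\calO$-lattice that is the direct sum of its intersections with the eigenspaces of $\mu$. In this section we fix a lattice $T$ in $W$.

The group $\mu$ acts trivially on $M:=T/tT$. The module $M$ is silent, since the characteristic polynomial of any element of $G_K$ on $V$ reduces to its characteristic polynomial on $A[\ell]$.

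We write $\partial$ for the endomorphism of $M$ induced by $(z-1)/t$. It acts as $j$ on the part of $M$ that corresponds to the character $z\mapsto\zeta^j$, and so $\partial^{\ell-1}=1$. The rule $\eta(z^i):=i\partial$ defines a $G_K$-equivariant homomorphism $\eta:\mu\to\End(M)$.

\subsection{Two-term representatives}

\subsubsection{}
In this subsection $v$ runs over the finite places in $S$, and we fix the groups $G_v$.

We write $\Xi$ for the group of admissible cocycles $\xi$ that are equipped with elements $z_v$ of $\mu$ such that $\xi(g)=g(z_v)/z_v$ for all $g$ in $G_v$. Each element of $\Xi$ defines a class in $H^1(G,S;\mu)$. The group $\Xi$ is infinite, because $H^1(G,\mu)$ is infinite by Kummer theory and the local conditions at $S$ have finite index.

For $\xi$ in $\Xi$ we write $T_\xi$ and $W_\xi$ for the twisted representations. Multiplication by $z_v$ is then an isomorphism of $G_v$-modules $T_\xi\to T$.

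For each $v$ we fix a finitely generated free $\calO$-module $U_v$ and a homomorphism $\iota_v:U_v\to Z^1(G_v,T)$ whose image in cohomology is $H^1_f(K_v,T)$. We set $U:=\bigoplus_vU_v$. We use $U$, placed in degree one, as the local condition of a Selmer complex (compare \cite[\S6.1]{nek} and \cite[\S2.3]{bmc}). That is, we write $\calC_\xi$ for the mapping fibre of
\[ C^\bullet(G,T_\xi)\oplus U[-1]\to\bigoplus_vC^\bullet(G_v,T),\qquad (c,(u_v))\mapsto\bigl(z_v\cdot c|_{G_v}-\iota_v(u_v)\bigr)_v .\]

The underlying graded module $\calC$ of this complex does not depend on $\xi$, and its differential $\delta_\xi$ is congruent to $\delta_1$ modulo $t$.

There is an exact sequence
\[ 0\to\ker\Bigl(E\otimes U\to\bigoplus_vH^1(K_v,W)\Bigr)\to E\otimes H^1(\calC_\xi)\to H^1_f(K,W_\xi)\to0 \]
whose first term does not depend on $\xi$. Here we use Lemma \ref{silent lemma}(ii) and the vanishing of the groups $H^0(K_v,W)$.

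\subsubsection{}\label{gauss}
By \S\ref{pt} the cohomology of $\calC_1/t$ is finite, and it vanishes outside degrees one and two because $M$ and $M^*$ have no non-zero invariants.

Each $\calC^i$ is torsion-free and $t$-adically complete, and so it is the completion of the free module on any lift of a basis of $\calC^i/t$. We choose a direct summand $D^i$ of $\calC^i$ that lifts a complement to the cocycles in $\calC^i/t$, and we set $B^{i+1}:=\delta_1(D^i)$. The modules $B^i\oplus D^i$ form a contractible subcomplex that is a direct summand in each degree. It therefore has a complementary subcomplex $P^\bullet$, so that
\[ \calC^i=P^i\oplus B^i\oplus D^i .\]
The modules $P^i$ are finitely generated and free, they vanish unless $i\in\{1,2\}$, and the differential of $P^\bullet$ vanishes modulo $t$.

Now let $\Lambda$ be a local $\calO$-algebra that is finite and free over $\calO$. Let $\delta$ be a $\Lambda$-linear differential on $\calC\otimes\Lambda$ that is congruent to $\delta_1$ modulo the maximal ideal. Then its components $D^i\otimes\Lambda\to B^{i+1}\otimes\Lambda$ are bijective. Using them as pivots for row and column operations, one splits $(\calC\otimes\Lambda,\delta)$ as the direct sum of a contractible complex and the complex $P^1\otimes\Lambda\to P^2\otimes\Lambda$ with differential
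\begin{equation}\label{schur}
\delta_{P^2,P^1}-\delta_{P^2,D^1}\circ(\delta_{B^2,D^1})^{-1}\circ\delta_{B^2,P^1}.
\end{equation}
Here $\delta_{Y,X}$ is the component of $\delta$ from $X\otimes\Lambda$ to $Y\otimes\Lambda$. This splitting commutes with change of the ring $\Lambda$.

We write $\Theta(\xi):P^1\to P^2$ for the map (\ref{schur}) in the case that $\Lambda=\calO$ and $\delta=\delta_\xi$. Then $H^1(\calC_\xi)$ is the kernel of $\Theta(\xi)$, and so
\begin{equation}\label{rank formula}
\dim_EH^1_f(K,W_\xi)+{\rm rank}\,\Theta(\xi)\ \text{ is independent of }\xi .
\end{equation}

\subsection{Taylor coefficients and Bockstein homomorphisms}

\subsubsection{}
We fix elements $\xi_1,\dots,\xi_n$ of $\Xi$ and for $I\subseteq[n]$ set $\xi_I:=\prod_{i\in I}\xi_i$. For $J\subseteq[n]$ we set
\[ R_J:=\FF[x_j:j\in J]/(x_j^2:j\in J)\quad\text{and}\quad x_J:=\prod_{j\in J}x_j .\]

We write $N_J$ for the module $M\otimes R_J$ on which $g$ in $G$ acts as
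\[ \prod_{j\in J}\bigl(1+x_j\,\eta(\xi_j(g))\bigr)\cdot g .\]
It has a filtration by copies of $M$ and so is silent. We identify $N_J^*$ with $M^*\otimes R_J$ by taking coefficients of $x_J$. The action of $G$ on $N_J^*$ is then given by the same formula, provided that $\partial$ acts on $M^*$ as the negative of its transpose.

\begin{lemma}\label{taylor}
There are homomorphisms $\theta_J:P^1\to P^2$, each of which depends only on $(\xi_j)_{j\in J}$, such that for every $I\subseteq[n]$ one has
\[ \Theta(\xi_I)=\sum_{J\subseteq I}t^{|J|}\theta_J .\]
\end{lemma}

\begin{proof}
Let $X_j$ be the function on the set of subsets $I$ of $[n]$ that has value $t$ if $j\in I$ and $0$ otherwise. Let $\Lambda$ be the $\calO$-algebra that these functions generate. Since $X_j^2=tX_j$, it is local and has as a basis the products $X_J=\prod_{j\in J}X_j$.

The differential $\delta_\xi$ depends on $\xi$ only through the action on $T$ of the elements $\xi(g)$ and $z_v$. As endomorphisms of $T$ one has
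\[ \xi_I(g)=\prod_{j\in[n]}\Bigl(1+X_j(I)\,\frac{\xi_j(g)-1}{t}\Bigr),\]
and similarly for $z_v$. The differentials $\delta_{\xi_I}$ are therefore the specialisations of a single differential $\delta$ on $\calC\otimes\Lambda$. We write the corresponding map (\ref{schur}) as $\sum_JX_J\theta_J$ and evaluate at $I$. This gives the formula, and the assertion about dependence follows from it by M\"obius inversion.
\end{proof}

We write $\calC(N_J)$ for the complex obtained from $(\calC\otimes\Lambda,\delta)$ by factoring out $t$ and the $X_j$ with $j\notin J$. It is a Selmer complex for $N_J$. By \S\ref{gauss} it is represented by
\begin{equation}\label{small complex}
P^1\otimes R_J\xrightarrow{\ \sum_{I\subseteq J}x_I\theta_I\ }P^2\otimes R_J .
\end{equation}

\subsubsection{}
For a further element $\xi$ of $\Xi$ we write $\theta_J(\xi)$ for the coefficient that Lemma \ref{taylor} attaches to the family comprising $(\xi_j)_{j\in J}$ and $\xi$. In the next result cup products are formed by means of $\eta$.

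\begin{lemma}\label{bockstein}
Assume that $\theta_I\equiv0\pmod t$ for all $I\subseteq J$. Then for each $p$ in $P^1$ and each $\beta$ in $\Hom(P^2,\calO)$ there are classes $p_J$ in $H^1(G,N_J)$ and $\beta_J$ in $H^1(G,N_J^*)$ with the following properties.
\begin{itemize}
\item[(i)] For every $\xi$ in $\Xi$ one has $\beta\,\theta_J(\xi)\,p\equiv\langle\xi\cup p_J,\beta_J\rangle\pmod t$.
\item[(ii)] The reductions of $p_J$ and $\beta_J$ modulo all of the $x_j$ are $p_\emptyset$ and $\beta_\emptyset$.
\end{itemize}
\end{lemma}

\begin{proof}
By assumption the differential in (\ref{small complex}) vanishes, so that $H^i(\calC(N_J))=P^i\otimes R_J$.

We define $p_J$ to be the image of $p\otimes1$ in $H^1(G,N_J)$. We define $\beta_J$ to be the class that corresponds under the duality of \S\ref{pt} to the linear form
\[ H^2(G,S;N_J)\to H^2(\calC(N_J))=P^2\otimes R_J\xrightarrow{\ \beta\ }R_J\to\FF ,\]
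where the last map takes the coefficient of $x_J$. Claim (ii) follows from the compatibility of (\ref{small complex}) with the maps $R_J\to\FF$ and $x_J\FF\to R_J$.

To prove claim (i) we adjoin $\xi$ to the family, with a new variable $x$. We compute in two ways the connecting homomorphism $H^1(\calC(N_J))\to H^2(\calC(N_J))$ that arises from
\[ 0\to R_J\xrightarrow{\ x\ }R_J[x]/(x^2)\to R_J\to0 .\]

In terms of (\ref{small complex}) it is $\sum_{I\subseteq J}x_I\theta_I(\xi)$. In terms of cochains it sends a cocycle with global component $c$ to the cocycle with global component $(g,h)\mapsto\eta(\xi(g))\,gc(h)$ and local components $\eta(z_v)\,c|_{G_v}$. This is the image of the class $\xi\cup c$ in $H^2(G,S;N_J)$. Claim (i) follows on applying $\beta$ and taking the coefficient of $x_J$.
\end{proof}

\section{Reduction of the Selmer rank}\label{descent section}

In this section we prove Proposition \ref{descent prop}, and we assume its hypotheses throughout.

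\subsection{The choice of lattice}

\subsubsection{}
Let $V_1$ be the sum of the spaces $V_\chi$ as $\chi$ runs over one $G_K$-orbit, and let $V_2$ be the sum of the corresponding spaces $V_{\chi^{-1}}$. We set $W:=V_1\oplus V_2$. By Shapiro's Lemma each space $H^1_f(K,V_i)$ has dimension $r(A)$, and in the same way
\begin{equation}\label{2r}
\dim_EH^1_f(K,W_\xi)=2r(A_\xi).
\end{equation}

The sum of the pull-backs under $\mu$ of any polarisation of $A$ is a $\mu$-invariant polarisation over $K$. Its Weil pairing $e$ restricts to a perfect pairing $V_1\times V_2\to E(1)$. Hence
\[ s\bigl((x_1,x_2),(y_1,y_2)\bigr):=e(x_1,y_2)+e(y_1,x_2)\]
is a non-degenerate \emph{symmetric} pairing $W\times W\to E(1)$. It is $\mu$-invariant and $G_K$-equivariant.

By (H$_1$) each $V_i$ is absolutely irreducible under $\mu\rtimes G_K$. If $[K':K]$ is odd, then $V_1$ and $V_2$ are not isomorphic, and we choose non-zero classes $a_i$ in $H^1_f(K,V_i)$. If $[K':K]$ is even, then $V_1=V_2$, and we choose linearly independent classes $a_1$ and $a_2$ in $H^1_f(K,V_1)$.

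In both cases the class $(a_1,a_2)$ does not come from any proper $\mu\rtimes G_K$-stable subspace of $W$.

\begin{lemma}\label{lattice lemma}
There is a lattice $T$ in $W$, a cocycle $a:G_S\to T$ that represents $(a_1,a_2)$, and an integer $k_0$ with the following property. Scale $s$ so that $s(T,T)=\calO(1)$ and regard it as a pairing on $M=T/tT$. Let $a'$ and $a''$ be cocycles $G_{K'}\to M$ that are both cohomologous to the reduction of $a$. Then for every positive integer $k\equiv k_0\pmod{\ell-1}$ there are $\sigma'$ and $\sigma''$ in $G_{K'}$ with
\[ s\bigl(\partial^ka'(\sigma'),a''(\sigma'')\bigr)\ne0 .\]
\end{lemma}

\begin{proof}
Any cocycle $a$ in the given class defines an affine action $x\mapsto gx+a(g)$ of $G_K$ on $W$. By compactness this action preserves some coset $x+T$ of a lattice $T$.

Suppose that there were an infinite strictly decreasing chain of such cosets. Its intersection would be a stable coset $x+T_\infty$, where $T_\infty$ spans a proper $\mu\rtimes G_K$-stable subspace of $W$. The cocycle $g\mapsto gx+a(g)-x$ would take values in this subspace, which is impossible. There is therefore a minimal stable coset, and after changing $a$ by a coboundary we may assume that it is $T$ itself. We write $\bar a$ for the reduction of $a$ modulo $t$.

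Consider the $G_{K'}$-submodules $M'$ of $M$ for which $\bar a$ vanishes in $H^1(K',M/M')$. If $M'$ and $M''$ are two of these, then so is $M'\cap M''$. This follows from the exact sequence
\[ 0\to M/(M'\cap M'')\to M/M'\oplus M/M''\to M/(M'+M'')\to0 ,\]
whose last term has no non-zero $G_{K'}$-invariant by (H$_2$). Hence there is a smallest such submodule $M_0$, and by uniqueness it is stable under $G_K$.

The module $M_1:=\sum_i\partial^iM_0$ is stable under $G_K$ and $\partial$, and so its pre-image $T_1$ in $T$ is a lattice. As $[K':K]$ is prime to $\ell$, the class of $\bar a$ vanishes in $H^1(K,M/M_1)$. Some coset of $T_1$ in $T$ is therefore stable, and minimality implies that $M_1=M$.

The $\mu$-invariance of $s$ implies that
\begin{equation}\label{adjoint}
s(\partial x,y)=-s(x,\partial y)\quad\text{for all }x,y\in M .
\end{equation}
Since $s$ does not vanish on $M=M_1$, it follows that $s(\partial^{k_0}M_0,M_0)\ne0$ for some $k_0$.

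Finally, the values of $a'$ span a $G_{K'}$-submodule of $M$, and by definition of $M_0$ this submodule contains $M_0$. The same is true of $a''$. The claim follows because $\partial^{\ell-1}=1$.
\end{proof}

\subsubsection{}\label{p and beta}
We now apply the constructions of \S\ref{selmer section} to this lattice $T$.

The localisations of $a$ belong to $H^1_f(K_v,T)$, and so $a$ lifts to an element $p$ of $H^1(\calC_1)=\ker\Theta(1)\subseteq P^1$.

The cocycle $b:=s(-,a)$ defines a Selmer class for $\Hom(T,\calO(1))$. Cup product with $b$ is a linear form $H^2(G,S;T)\to\calO$. It kills the image of $U$ by the orthogonality of the groups $H^1_f$ under local duality \cite[Prop. 3.8]{bk}. It therefore defines a linear form on $H^2(\calC_1)={\rm cok}\,\Theta(1)$, and hence a linear form $\beta$ on $P^2$.

Thus $\Theta(1)p=0$ and $\beta\,\Theta(1)=0$. The classes $p_\emptyset$ and $\beta_\emptyset$ of Lemma \ref{bockstein} are the reductions of $a$ and $b$.

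\subsection{Prescribing the Taylor coefficients}

\begin{proposition}\label{universal}
Let $k\ge3$ be congruent to $k_0$ modulo $\ell-1$. Let $n\ge 0$ and let $h$ be any function from the set of $k$-element subsets of $[n]$ to $\FF$. Then there are $\xi_1,\dots,\xi_n$ in $\Xi$ with the following properties.
\begin{itemize}
\item[(i)] $\beta\,\theta_J\,p\equiv h(J)\pmod t$ whenever $|J|=k$.
\item[(ii)] $\theta_J\equiv0\pmod t$ whenever $|J|<k$.
\item[(iii)] There are primes $q_1,\dots,q_n$ in $\calP$ such that $\xi_j$ is ramified at $q_i$ if and only if $i=j$.
\end{itemize}
\end{proposition}

\begin{proof}
We use induction on $n$. If $n=0$, then the claim is that $\Theta(1)\equiv0\pmod t$, which is true by construction. We therefore assume that $\xi_1,\dots,\xi_n$ are given and construct $\xi_{n+1}$.

Let $S'$ be the union of $S$ and the finitely many primes at which some $\xi_j$ ramifies. Let $\Xi'$ be the finite index subgroup of $\Xi$ comprising elements that are trivial on $G_q$ for all $q$ in $S'\setminus S$. By Lemma \ref{bockstein} the map
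\[ L:\Xi'\to\bigoplus_{|J|\le k-2}\Hom(P^1,P^2)/t\ \oplus\bigoplus_{|J|=k-1}\FF ,\qquad \xi\mapsto\bigl((\theta_J(\xi))_J,(\beta\,\theta_J(\xi)\,p)_J\bigr)\]
is a homomorphism. Here $J$ runs over subsets of $[n]$.

It is enough to show that the image of $L$ contains the second direct sum. Indeed, we can then choose $\xi_{n+1}$ in $\Xi'$ to satisfy (i) and (ii). The kernel of $L$ is infinite, whilst only finitely many elements of $\Xi$ are unramified outside $S'$. We can thus also arrange that $\xi_{n+1}$ ramifies at a prime $q_{n+1}$ outside $S'$, and this gives (iii).

So let $\lambda$ be a linear form that vanishes on the image of $L$, and fix $J$ with $|J|=k-1$. We must show that the coefficient $\lambda_J$ of $\lambda$ at $J$ vanishes.

By Lemma \ref{bockstein} the relation $\lambda\circ L=0$ has the form
\[ \sum_\nu\langle\xi\cup p^\nu,b^\nu\rangle=0\quad\text{for all }\xi\in\Xi' ,\]
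where $p^\nu$ and $b^\nu$ are cocycles of $G_{S'}$ with values in $N_{J_\nu}$ and $N_{J_\nu}^*$ and $|J_\nu|\le k-1$. Exactly one term has $J_\nu=J$, and it is $\langle\xi\cup\lambda_Jp_J,\beta_J\rangle$.

We apply Lemma \ref{cheb} below to the direct sum of the modules $N_{J_\nu}$. It shows that
\begin{equation}\label{symmetry}
\sum_\nu\Bigl(\bigl(\partial p^\nu(\gamma'),b^\nu(\gamma'')\bigr)-\bigl(\partial p^\nu(\gamma''),b^\nu(\gamma')\bigr)\Bigr)=0
\end{equation}
for all $\gamma'$ and $\gamma''$ in $G_{K'}$ that act trivially on $A[\ell]$ and on every $N_I$. Here $(\,,)$ is the evaluation pairing, with $\mu$ written additively.

We now construct suitable elements $\gamma'$ and $\gamma''$. For each $j$ we choose $\tau_j$ in the inertia subgroup of $G_{q_j}$ with $\xi_j(\tau_j)=z$. It acts trivially on $A[\ell]$ and on $\mu$. By (iii) it acts on both $N_I$ and $N_I^*$ as $1+x_j\partial$ if $j\in I$, and trivially otherwise. In particular, its action commutes with that of $G_{K'}$.

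Let $c$ be a cocycle with values in $N_I$ or $N_I^*$. By Lemma \ref{silent lemma}(i) there is a unique element $m$ for which the cocycle $c^{(j)}(g):=c(g)-(g-1)m$ vanishes on $G_{q_j}$. For $\sigma$ in $G_{K'}$ the commutator $[\tau_j,\sigma]$ acts trivially on the module, and one has
\begin{equation}\label{commutator}
c([\tau_j,\sigma])=(\tau_j-1)c(\sigma)-(\sigma-1)c(\tau_j)=(\tau_j-1)\,c^{(j)}(\sigma).
\end{equation}

Since $k\ge3$ we can write $J$ as the disjoint union of non-empty sets $J'=\{i_1,\dots,i_{e'}\}$ and $J''=\{j_1,\dots,j_{e''}\}$. For $\sigma'$ and $\sigma''$ in $G_{K'}$ we set
\[ \gamma':=[\tau_{i_{e'}},[\,\cdots[\tau_{i_1},\sigma']\cdots]]\quad\text{and}\quad\gamma'':=[\tau_{j_{e''}},[\,\cdots[\tau_{j_1},\sigma'']\cdots]] .\]
These elements act trivially on $A[\ell]$ and on every $N_I$. Repeated use of (\ref{commutator}) gives
\[ c(\gamma')=\begin{cases}x_{J'}\,\partial^{e'}c^{(i_1)}(\sigma'),&\text{if }J'\subseteq I,\\ 0,&\text{otherwise,}\end{cases}\]
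and there is a similar formula for $c(\gamma'')$.

The term with index $\nu$ in (\ref{symmetry}) therefore vanishes unless $J_\nu$ contains $J$, that is unless $J_\nu=J$. In the remaining term the factor $x_{J'}x_{J''}=x_J$ occurs, and so it depends only on the reductions of $p_J$ and $\beta_J$ modulo the $x_j$. By Lemma \ref{bockstein}(ii) and \S\ref{p and beta} these reductions are the classes of $\bar a$ and $s(-,\bar a)$.

We set $y':=\bar a^{(i_1)}(\sigma')$ and $y'':=\bar a^{(j_1)}(\sigma'')$. Then (\ref{symmetry}) becomes
\[ 0=\lambda_J\Bigl(s(\partial^{e'+1}y',\partial^{e''}y'')-s(\partial^{e''+1}y'',\partial^{e'}y')\Bigr)=2(-1)^{e''}\lambda_J\,s(\partial^ky',y'').\]
The second equality uses (\ref{adjoint}), the symmetry of $s$ and the equality $e'+e''+1=k$.

By Lemma \ref{lattice lemma} we can choose $\sigma'$ and $\sigma''$ so that $s(\partial^ky',y'')\ne0$. As $\ell$ is odd, it follows that $\lambda_J=0$.
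\end{proof}

\subsection{The proof of Proposition \ref{descent prop}}

\subsubsection{}
By an `ordered $k$-graph' we mean a finite totally ordered set together with a collection of $k$-element subsets, called edges. A `copy' of one ordered $k$-graph in another is a subset on which the induced order and edges form an isomorphic structure.

We use the following theorem of Ne\v set\v ril and R\"odl \cite{nr1,nr2}, which was also proved by Abramson and Harrington \cite{ah}. Given ordered $k$-graphs $\calG_0$ and $\calG_1$ and a finite set of colours, there is an ordered $k$-graph $\calG_2$ such that every colouring of the copies of $\calG_0$ in $\calG_2$ is constant on those that lie inside some copy of $\calG_1$.

If $\calG_0$ has $j<k$ elements, then its copies are simply the $j$-element subsets. Applying the theorem successively for $j=1,\dots,k-1$ we obtain the following statement.
\begin{itemize}
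\item[(R)] Given $\calG_1$ and a finite set of colours, there is an ordered $k$-graph $\calG_2$ with the following property. For every colouring of its subsets of size less than $k$, there is a copy of $\calG_1$ in which the colour of such a subset depends only on its size.
\end{itemize}

\subsubsection{}
We choose decompositions of $P^1$ and $P^2$ with respect to which
\[ \Theta(1)=\begin{pmatrix}0&0\\0&\Delta\end{pmatrix},\]
where $\Delta$ is a square matrix, possibly empty, of non-zero determinant. Then $p$ belongs to the first summand of $P^1$ and $\beta$ vanishes on the second summand of $P^2$.

We choose $\kappa\ge0$ such that $t^\kappa\Delta^{-1}$ is integral. We then fix $k>\max(\kappa,2)$ congruent to $k_0$ modulo $\ell-1$ and set $n_1:=k!\,\ell^{k+1}$. For $1\le j<k$ the integer $\binom{n_1}{j}=\frac{n_1}{j}\binom{n_1-1}{j-1}$ is divisible by $\ell^{k+1}$.

Let $\calG_1$ be an ordered $k$-graph with $n_1$ elements and exactly one edge. Let $\calG_2$ be given by (R) for the set of colours $\Hom(P^1,P^2)/t^{k+1}$, and identify its underlying set with $[n]$. Let $h$ be the characteristic function of its set of edges, and choose $\xi_1,\dots,\xi_n$ as in Proposition \ref{universal}.

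We colour each subset $J$ of size less than $k$ by the class of $\theta_J$. By (R) there is a copy $I$ of $\calG_1$ on which this class depends only on $|J|$. In the formula of Lemma \ref{taylor} for $\Theta(\xi_I)$, the terms with $|J|=j$ then have sum zero modulo $t^{k+1}$ for each $j$ with $1\le j<k$. Hence
\[ \Theta(\xi_I)\equiv\Theta(1)+t^k\sum_{J\subseteq I,\ |J|=k}\theta_J\pmod{t^{k+1}}.\]

Since $I$ contains exactly one edge, we can therefore write
\[ \Theta(\xi_I)=\begin{pmatrix}\Theta_{11}&\Theta_{12}\\ \Theta_{21}&\Delta+\Theta_{22}\end{pmatrix}\]
with every $\Theta_{ij}$ divisible by $t^k$ and with $\beta\,\Theta_{11}\,p\equiv t^k\pmod{t^{k+1}}$.

As $k>\kappa$, the matrix $\Delta+\Theta_{22}$ is invertible over $E$ and $t^\kappa(\Delta+\Theta_{22})^{-1}$ is integral. Thus
\[ \Theta_{11}-\Theta_{12}(\Delta+\Theta_{22})^{-1}\Theta_{21}\equiv\Theta_{11}\pmod{t^{2k-\kappa}},\]
and the left hand side is non-zero because $2k-\kappa\ge k+1$.

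The rank of $\Theta(\xi_I)$ is therefore greater than that of $\Theta(1)$. By (\ref{rank formula}) and (\ref{2r}) this means that $r(A_{\xi_I})<r(A)$, and Proposition \ref{descent prop} is proved.

\section{Parity}\label{parity section}

In this section we prove Proposition \ref{parity prop}. We write $K^+$ for the subfield of index two in the cyclic extension $K'/K$.

\subsection{Self-dual Selmer structures}

We fix $\chi$ and set $Y:=V_\chi\oplus V_{\chi^{-1}}$. This is a representation of $G_{K^+}$. The Weil pairing $e$ of a $\mu$-invariant polarisation is a perfect alternating pairing on $Y$ for which both summands are isotropic. By Shapiro's Lemma one has $r(A_\xi)=\dim_EH^1_f(K^+,Y_\xi)$ for every $\xi$.

Consider the $G_{K^+}$-stable $\calO$-lattices $L$ in $Y$ that are sums of eigenspaces of $\mu$ and are contained in their duals $L^\vee$, and choose a maximal one. Then $tL^\vee\subseteq L$. Indeed, if the least $i$ with $t^iL^\vee\subseteq L$ were at least two, then $L+t^{i-1}L^\vee$ would be a larger lattice of the same kind.

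We set $\pi:=\sqrt t$ and $\calO':=\calO[\pi]$. Then
\[ T':=\calO'L+\pi\calO'L^\vee\]
is a self-dual $\calO'$-lattice that is stable under $G_{K^+}$ and is a sum of eigenspaces of $\mu$. The modules $T'/tT'$ and $M':=T'/\pi T'$ do not change under twisting, and no silent element has a non-zero fixed point in $M'$.

For each cocycle $\xi$ and each place $v$ of $K^+$ we write $\calF_{\xi,v}$ for the image of $H^1_f(K^+_v,T'_\xi)$ in $H^1(K^+_v,M')$. These subspaces form a self-dual Selmer structure $\calF_\xi$ by \cite[Prop. 3.8]{bk}.

Since $H^0(K^+,M')$ vanishes, the Selmer group of $\calF_\xi$ is the $\pi$-torsion in the Bloch-Kato Selmer group of $T'_\xi\otimes\QQ_\ell/\ZZ_\ell$. The latter group has corank $r(A_\xi)$ over $\calO'$. By Flach \cite{flach}, its quotient by its maximal divisible subgroup has a perfect skew-symmetric pairing that is compatible with the action of $\calO'$. As $\ell$ is odd, the dimension of the Selmer group of $\calF_\xi$ is thus congruent to $r(A_\xi)$ modulo two.

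Mazur and Rubin \cite[Th. 1.4]{mr07} express the difference modulo two between the dimensions of two self-dual Selmer groups as a sum of local terms. In our case their result says that
\begin{equation}\label{mr formula}
r(A_\xi)-r(A)\equiv\sum_v\dim_\FF\bigl(\calF_{1,v}/(\calF_{1,v}\cap\calF_{\xi,v})\bigr)\pmod2
\end{equation}
(see also \cite{nek13}).

\subsection{The proof of Proposition \ref{parity prop}}

\subsubsection{}
The term at $v$ in (\ref{mr formula}) vanishes in each of the following cases.
\begin{itemize}
\item[-] The class of $\xi$ is trivial at $v$. Then an element of $\mu$ gives a local isomorphism between $T'_\xi$ and $T'$ that is the identity on $M'$.
\item[-] The place $v$ does not lie above $S$ and $\xi$ is unramified at $v$. Then both local conditions are the unramified one.
\item[-] The place $v$ lies above $\calP$. Then $H^1(K_v^+,M')$ vanishes, as in Lemma \ref{silent lemma}(i).
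\end{itemize}
This proves claim (i).

\subsubsection{}
To prove claim (ii) we choose a finite Galois extension $\Omega/K$. We require it to contain $K'$ and the maximal abelian extension of $K$ of exponent $\ell$ unramified outside $S$, and we require $G_\Omega$ to act trivially on $T'/tT'$.

There is an element of $\Gal(\Omega/K)$ of order prime to $\ell$ whose image generates $\Gal(K'/K)$. We choose a prime $q\notin S$, unramified in $\Omega$, with this Frobenius element.

The class of $q$ is then an $\ell$-th power in every ray class group whose modulus is supported on $S$. There is thus an element $\alpha$ of $K^\times$ that is locally an $\ell$-th power at $S$ and generates the product of $q$ and the $\ell$-th power of a fractional ideal. We let $\xi$ be a Kummer cocycle of $\alpha$.

There is only one place $\frq$ of $K^+$ above $q$, and only this place can contribute to (\ref{mr formula}). We set $\phi:=\Fr_\frq$. It inverts $\mu$ and acts on $T'/tT'$ with order prime to $\ell$.

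Both local conditions at $\frq$ have the same dimension as $(M')^\phi$, and $\calF_{1,\frq}$ is the unramified subspace. We claim that they have trivial intersection.

To see this we lift any $m$ in $(M')^\phi$ to an element $\tilde m$ of $T'$ that is fixed by $\phi$ modulo $t$. The coboundary of $t^{-1}\tilde m$ for the twisted action is then a cocycle of $G_\frq$ with values in $T'_\xi$, and so its reduction lies in $\calF_{\xi,\frq}$. At an inertia element $\tau$ with $\xi(\tau)=z$ this reduction takes the value $((z-1)/t)\,m$, which is non-zero if $m$ is non-zero. These classes therefore exhaust $\calF_{\xi,\frq}$, and only the zero class among them is unramified.

The term at $\frq$ is thus $\dim_\FF(M')^\phi$, and it remains to show that this is odd.

The element $\phi$ interchanges the two eigenspaces $M'_\chi$ and $M'_{\chi^{-1}}$, so that $(M')^\phi$ is isomorphic to the kernel of $1-\phi^2$ on $M'_\chi$. It also multiplies $e$ by $-1$. The non-degenerate form $B(x,y):=e(x,\phi y)$ on $M'_\chi$ therefore satisfies
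\[ B(y,x)=-e(\phi x,y)=e(\phi^2x,\phi y)=B(\phi^2x,y).\]
The kernel of $1-\phi^2$ is thus the radical of the alternating form $B(x,y)-B(y,x)$. Its dimension has the same parity as $\dim_\FF M'_\chi=n(A)$, which is odd by (H$_3$).

This proves Proposition \ref{parity prop}, and hence Theorem \ref{twist thm}.

\section{Plane curves}\label{curves section}

\subsection{A family of curves}

\subsubsection{}
We fix $K$ and $d\ge3$. We write $m$ for the odd member and $e$ for the even member of $\{d-1,d\}$. We also fix distinct finite places $v$ and $w$ of $K$ that do not divide $d(d-1)$, with uniformisers $\pi_v$ and $\pi_w$. Congruences between polynomials are understood coefficient by coefficient.

By weak approximation there is a polynomial $\Phi$ of degree $d$ in $K[y]$ that has $d-1$ distinct finite critical values and satisfies
\[ \Phi\equiv\begin{cases}\pi_v^{-1}y^d+1\pmod{\pi_v^2},&\text{if $d$ is even,}\\ y^d+\pi_vy\pmod{\pi_v^2},&\text{if $d$ is odd,}\end{cases}\qquad\Phi\equiv\pi_w^{-1}y^d+\pi_w\pmod{\pi_w^2}.\]
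Its geometric monodromy group is transitive and generated by transpositions, and so is the symmetric group $S_d$.

\begin{definition}
A polynomial $\Psi$ in $K[u]$ is `good' if its degree $m'$ divides $m$, it has no finite critical value in common with $\Phi$, and it is congruent to $u^{m'}$ modulo both $\pi_v^2$ and $\pi_w^2$.
\end{definition}

For a good polynomial $\Psi$ the affine curve $\Phi(y)=\Psi(u)$ is smooth. We write $X_\Psi$ for its smooth compactification and $J_\Psi$ for its Jacobian.

\begin{lemma}\label{good lemma}
Let $\Psi$ be good of degree $m'$.
\begin{itemize}
\item[(i)] The curve $X_\Psi$ is geometrically connected, and $u:X_\Psi\to\PP^1$ has degree $d$ and geometric monodromy group $S_d$.
\item[(ii)] If $d$ is even, then $u$ has one pole, of order $d$. If $d$ is odd, then it has $m'$ poles, each of order $d/m'$.
\item[(iii)] For each prime divisor $\ell$ of $m$, some element of $G_{K(\mu_\ell)}$ has no non-zero fixed point in $J_\Psi[\ell]$.
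\end{itemize}
\end{lemma}

\begin{proof}
Over $\overline K$, a common subcover of the Galois closures of $\Phi$ and $\Psi$ is unramified over the affine line and so is trivial. These Galois closures are thus linearly disjoint, which proves claim (i). Claim (ii) follows from Abhyankar's Lemma, since $m'$ is prime to $d$ if $d$ is even and divides $d$ if $d$ is odd.

To prove claim (iii) we adjoin to the maximal unramified extension of $K_v$ an element $\rho$ with $\rho^e=\pi_v$. If $d$ is even, we set $y=\rho y_1$ and $u=u_1$. If $d$ is odd, we set $y=\rho y_1$ and $u=\rho^{d/m'}u_1$ and divide the equation by $\rho^d$. The equation then has integral coefficients and reduces, in the two cases, to
\[ y_1^d+1=u_1^{m'}\qquad\text{and}\qquad y_1^d+y_1=u_1^{m'} .\]

Both of these curves are smooth. The closure in the weighted projective plane that is determined by the terms $y_1^d$ and $u_1^{m'}$ is also smooth at infinity. It is therefore a smooth projective model of $X_\Psi$.

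Let $\sigma$ be an inertia element at $v$ that multiplies $\rho$ by a primitive $e$-th root of unity. Since $v\nmid\ell$, it belongs to $G_{K(\mu_\ell)}$. By \cite[\S2]{st} it acts on $J_\Psi[\ell]$ through an automorphism $\gamma$ of the special fibre. In the two cases $\gamma$ has the form
\[ (y_1,u_1)\mapsto(\epsilon y_1,u_1)\qquad\text{and}\qquad(y_1,u_1)\mapsto(\epsilon y_1,\epsilon^{d/m'}u_1)\]
for a primitive $e$-th root of unity $\epsilon$.

The quotient by $\gamma$ is rational. In the first case it is the $u_1$-line. In the second case it is the line with coordinate $h=u_1/y_1^{d/m'}$, because $y_1^{e}=1/(h^{m'}-1)$. Hence $1+\gamma+\dots+\gamma^{e-1}$ kills the Jacobian of the special fibre. The fixed points of $\gamma$ are thus killed by $e$, which is prime to $\ell$.
\end{proof}

\subsubsection{}
The next result is the inductive step in the construction.

\begin{proposition}\label{step}
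Let $\Psi$ be good of degree $m'$ with $J_\Psi(K)=0$, and let $\ell$ be a prime divisor of $m/m'$. Then for infinitely many $c$ in $K$ there is an $\alpha$ in $K^\times$ such that $\Psi_1(u):=\Psi(c+\alpha u^\ell)$ is good and $J_{\Psi_1}(K)=0$.
\end{proposition}

\subsection{The proof of Proposition \ref{step}}

\subsubsection{}
We consider only those $c$ for which $\Psi(c)$ is not a critical value of $\Phi$. The finite critical values of $\Psi_1$ are those of $\Psi$ together with $\Psi(c)$. So $\Psi_1$ is good provided that
\begin{equation}\label{congruences}
c\equiv0\quad\text{and}\quad\alpha\equiv1\quad\text{modulo both }\pi_v^2\text{ and }\pi_w^2 .
\end{equation}

The curve $X_{\Psi_1}$ is the $\mu_\ell$-cover $X_{c,\alpha}$ of $X_\Psi$ that is given by $\alpha u_1^\ell=u-c$. As $\alpha$ varies, these covers are the twists of $X_{c,1}$ by all classes in $H^1(K,\mu_\ell)=K^\times/(K^\times)^\ell$.

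We write $A_{c,\alpha}$ for the Prym variety, that is the identity component of the kernel of the norm map from the Jacobian of $X_{c,\alpha}$ to $J_\Psi$. It is a $\mu$-variety, and the Jacobian of $X_{c,\alpha}$ is isogenous to $J_\Psi\times A_{c,\alpha}$.

The function $u-c$ has $d$ simple zeros. By Lemma \ref{good lemma}(ii) the cover is branched at the pole of $u$ if $d$ is even, and at no pole of $u$ if $d$ is odd. In both cases the number $\nu$ of branch points is odd. If $X_\Psi$ has genus $g$, then the Riemann-Hurwitz formula gives
\[ n(A_{c,\alpha})=2g-2+\nu ,\]
and so (H$_3$) holds. If $c$ satisfies (\ref{congruences}), then (H$_2$) holds by Lemma \ref{good lemma}(iii).

\subsubsection{}
We next consider (H$_1$). By Lemma \ref{good lemma}(i), over a dense open subset of the $u$-line over $\overline K$ one has $u_*\overline\QQ_\ell=\overline\QQ_\ell\oplus\calL$, where $\calL$ is an irreducible local system of rank $d-1\ge2$.

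Each eigenspace of $\mu_\ell$ in $H^1(A_{c,1},\overline\QQ_\ell)$ has the form
\[ H^1\bigl(\PP^1_{\overline K},j_*(u_*\overline\QQ_\ell\otimes\calL_\chi(c-u))\bigr),\]
where $\calL_\chi$ is a non-trivial Kummer sheaf and $j$ is the inclusion of a dense open subset. The summand $\overline\QQ_\ell$ contributes nothing to this group.

As $c$ varies over a dense open subset of the line, these eigenspaces thus form the middle convolution of $\calL$ with $\calL_\chi$. By a theorem of Katz, the middle convolution of an irreducible local system of rank at least two with a non-trivial Kummer sheaf is irreducible (see \cite[\S\S2.8--2.9]{katz} and \cite[Cor. 1.6.4]{dettweiler}). The geometric monodromy group of the family therefore acts absolutely irreducibly on each eigenspace.

Now consider the representation of the arithmetic fundamental group of this open subset on $T_\ell(A_{c,1})\oplus\mu_\ell$. By Serre's version of Hilbert's Irreducibility Theorem for $\ell$-adic Lie groups \cite[\S10.6]{serremw}, for all $c$ outside a thin subset of $K$ the group $G_K$ has the same image as the whole fundamental group. The image of $G_{K(\mu_\ell)}$ then contains the geometric monodromy group, and so (H$_1$) holds.

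After enlarging the thin set we may also assume that $G_K$ permutes the $d$ zeros of $u-c$ through the full group $S_d$. The elements $c$ that satisfy (\ref{congruences}) do not form a thin set (see \cite[\S3.5]{serretopics}). Infinitely many $c$ therefore satisfy all of these conditions, and we fix one.

\subsubsection{}
We choose two finite places $r_1$ and $r_2$, different from $v$ and $w$, at which the Jacobian of $X_{c,1}$ has good reduction. We require their residue characteristics to differ from each other and from $\ell$. We then choose $\alpha_0$ in $K^\times$ that satisfies (\ref{congruences}) and has valuation one at $r_1$ and $r_2$.

We apply Theorem \ref{twist thm} to $A_{c,\alpha_0}$ with $\Sigma=\{v,w,r_1,r_2\}$. This gives an element $\alpha_1$ of $K^\times$ that is locally an $\ell$-th power at $\Sigma$ and for which $A_{c,\alpha_0\alpha_1}(K)$ is finite. After multiplying it by an $\ell$-th power in $K^\times$ we may assume that $\alpha_1$ is close to $1$ at each place in $\Sigma$.

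We set $\alpha:=\alpha_0\alpha_1$. Then $\Psi_1$ is good and $J_{\Psi_1}(K)$ is finite.

\subsubsection{}
It remains to show that $J_{\Psi_1}(K)$ has no point $x$ of prime order. For such a point we choose $r_i$ prime to its order. The inertia group at $r_i$ acts on the torsion of this order through a surjection onto $\mu_\ell$, because $\alpha$ has valuation one at $r_i$. Hence $x$ is fixed by $\mu_\ell$.

By Hilbert's Theorem 90 and the vanishing of $H^2(\mu_\ell,\overline K^\times)$, the class $x$ is represented over $\overline K$ by a $\mu_\ell$-invariant divisor. Let $(n_R)$ be the vector of its multiplicities modulo $\ell$ at the ramification points $R$. An invariant principal divisor is the divisor of a power of $u_1$ times a function on $X_\Psi$. The vector $(n_R)$ is therefore determined by $x$ up to multiples of the vector attached to ${\rm div}(u_1)$, which has entry $1$ at each of the $d$ zeros of $u_1$.

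Let $\sigma$ in $G_K$ act on these zeros as a transposition. Since $x$ is rational, $\sigma$ changes $(n_R)$ by a multiple of the vector attached to ${\rm div}(u_1)$. Since $d\ge3$, the element $\sigma$ fixes one of the zeros, and so this multiple vanishes. Hence $n_R$ has the same value at all of the zeros, and we may assume that this value is $0$.

There is at most one further ramification point. The multiplicity there also vanishes modulo $\ell$, because $x$ has degree zero. Thus $x$ is the pull-back of a point of $J_\Psi(\overline K)$.

Pull-back is injective for a ramified cover of prime degree. This point therefore belongs to $J_\Psi(K)=0$, which is a contradiction. Proposition \ref{step} is proved.

\subsection{The proofs of Theorem \ref{main} and Corollary \ref{cor}}

\subsubsection{}
The polynomial $u$ is good and its curve is rational. Applying Proposition \ref{step} once for each prime factor of $m$, counted with multiplicity, we obtain a good polynomial $\Psi$ of degree $m$ with $J_\Psi(K)=0$.

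Let $C$ be the plane curve of degree $d$ that is defined by
\[ f(x,y,u):=x^d\bigl(\Phi(y/x)-\Psi(u/x)\bigr).\]
If $d$ is odd, then the line $x=0$ meets $C$ in $d$ distinct points. If $d$ is even, then it meets $C$ only in the point $\infty:=(0:0:1)$, at which $\partial f/\partial x$ does not vanish. In both cases $C$ is smooth and so is equal to $X_\Psi$.

Thus $J_C(K)=0$, and the degree map on $\Pic(C)$ is injective. If $d$ is even, then $\Pic(C)$ is therefore generated by $\infty$.

If $d$ is odd, then
\[ f\equiv\pi_w^{-1}y^d+\pi_wx^d-u^d\pmod{\pi_w^2}.\]
Consider a finite extension of $K_w$ whose ramification index is not divisible by $d$, and a primitive integral triple $(x,y,u)$ in this extension. The non-zero terms on the right hand side have distinct valuations, since $d$ is odd, and the least of these valuations is at most that of $\pi_w$. Hence $f(x,y,u)\ne0$. It follows that every closed point of $C$ has degree divisible by $d$, and so $\Pic(C)$ is generated by $\calO_C(1)$.

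\subsubsection{}
Now assume that $d\ge4$, and let $c$ vary in the last application of Proposition \ref{step}, so that $\Psi(u)=\Psi_0(c+\alpha u^\ell)$ for a fixed $\Psi_0$. The automorphism $u\mapsto zu$ of $C$ fixes the line $u=0$ pointwise, and this line meets $C$ in the $d$ roots of $\Phi(y)-\Psi_0(c)$.

Every isomorphism between smooth plane curves of degree at least four is linear, and such a curve has only finitely many automorphisms. A single isomorphism class over $\overline K$ thus gives rise to only finitely many projective equivalence classes of these sets of $d$ points.

As $\Psi_0(c)$ approaches a critical value of $\Phi$, exactly two of the $d\ge4$ points collide. The equivalence class is therefore a non-constant algebraic function of $c$, and so it takes each value only finitely often. This completes the proof of Theorem \ref{main}.

\subsubsection{}
The ring $K[x,y,u]/(f)$ is normal and its divisor class group is the quotient of $\Pic(C)$ by $\calO_C(1)$. If $d$ is even, then $K[y,u]/(f(1,y,u))$ is a Dedekind domain whose class group is the quotient of $\Pic(C)$ by $\infty$. Corollary \ref{cor} follows.

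\appendix

\section{Poitou-Tate duality and commutators}\label{appendix}

We prove here the result that was used in Proposition \ref{universal}. We keep the notation of \S\ref{silent section} and \S\ref{selmer section}.

Let $S'$ be a finite set with $S\subseteq S'\subseteq S\cup\calP$, and let $\Xi'$ be the subgroup of $\Xi$ comprising elements that are trivial on $G_q$ for all $q$ in $S'\setminus S$. Let $N$ be a silent $G_{S'}$-module with an equivariant homomorphism $\eta:\mu\to\End(N)$, and set $\partial:=\eta(z)$.

\begin{lemma}\label{cheb}
Let $p$ and $b$ be cocycles of $G_{S'}$ with values in $N$ and $N^*$. Assume that $\langle\xi\cup p,b\rangle=0$ for all $\xi$ in $\Xi'$. Then
\[ \bigl(\partial p(\gamma'),b(\gamma'')\bigr)=\bigl(\partial p(\gamma''),b(\gamma')\bigr)\]
for all $\gamma'$ and $\gamma''$ in $G_{K'}$ that act trivially on $N$ and $A[\ell]$.
\end{lemma}

\begin{proof}
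For $y$ in $N$ and $y^*$ in $N^*$ we write $\{y,y^*\}$ for the endomorphism $x\mapsto y^*(\eta(x)y)$ of $\mu$. This defines a $G_K$-invariant pairing with values in $\End(\mu)=\FF$. Hence
\[ c(g,h):=\{p(g),gb(h)\}\]
is a $2$-cocycle of $G_{S'}$ with trivial coefficients. We must show that $c(\gamma',\gamma'')=c(\gamma'',\gamma')$.

Consider the continuous functions $\omega:G_{S'}\to\FF$ that satisfy
\begin{equation}\label{primitive}
\omega(g)+\omega(h)-\omega(gh)=c(g,h).
\end{equation}
There are only finitely many of them, and possibly none, because $\Hom(G_{S'},\FF)$ is finite. We can thus choose a finite quotient $\Gamma$ of $G_{S'}$ through which all of these functions factor, as well as $p$, $b$ and the actions on $N$, $\mu$ and $A[\ell]$.

We fix a silent element $\sigma$ and set $\gamma:=[\gamma',\gamma'']$. Then $\sigma\gamma$ is also silent, and both $p$ and $b$ vanish at $\gamma$. By the Chebotarev Density Theorem there are distinct primes $q_1$ and $q_2$ in $\calP\setminus S'$, and decomposition groups at them, for which $\Fr_{q_1}$ and $\Fr_{q_2}$ have the same images in $\Gamma$ as $\sigma$ and $\sigma\gamma$. We set $Q:=\{q_1,q_2\}$.

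For each $q$ in $Q$ the restriction of $p$ to $G_q$ is the coboundary of the same element $y:=(\sigma-1)^{-1}p(\sigma)$. The cocycle $c$, together with the local cochains $g\mapsto\{y,b(g)\}$, therefore represents a class $p\cup b$ in $H^2(G_{S'\cup Q},Q;\FF)$.

Every class $\xi$ in $H^1(G_{S'\cup Q},S';\mu)$ has a representative that gives an element of $\Xi'$. By associativity of cup products its pairing with $p\cup b$ is $\langle\xi\cup p,b\rangle$, and this vanishes by assumption. Since the pairing (\ref{duality}) is perfect, the class $p\cup b$ is zero.

There is thus a function $\omega$ on $G_{S'\cup Q}$ that satisfies (\ref{primitive}) and is such that
\[ \omega(g)=\{y,b(g)\}\quad\text{for all }g\in G_q\text{ and }q\in Q .\]

The value $c(g,h)$ vanishes if $g$ or $h$ lies in the kernel of $G_{S'\cup Q}\to G_{S'}$. On this kernel $\omega$ is therefore a conjugation-invariant homomorphism. It vanishes on the inertia groups at $Q$, and so on the whole kernel. By (\ref{primitive}) it then factors through $G_{S'}$, and hence through $\Gamma$.

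It follows that
\[ \omega(\sigma\gamma)=\{y,b(\sigma\gamma)\}=\{y,b(\sigma)\}=\omega(\sigma).\]
Since $c(\sigma,\gamma)=0$ we deduce that $\omega(\gamma)=0$. Since $\gamma'\gamma''=\gamma\cdot\gamma''\gamma'$ and $c(\gamma,\gamma''\gamma')=0$, we then have $\omega(\gamma'\gamma'')=\omega(\gamma''\gamma')$. By (\ref{primitive}) this is the equality $c(\gamma',\gamma'')=c(\gamma'',\gamma')$.
\end{proof}

\end{document}
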